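\documentclass[]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbf K}
\newcommand{\E}{\mathbf E}
\newcommand{\N}{\mathcal N}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\db}{\bar\partial}

\begin{document}

\begin{center}
{\large\bf Spectral decay of space and frequency limiting operators in every dimension: a Monge--Amp\`ere law.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 0.5cm

\noindent{\bf Abstract}--- The exponential decay of the eigenvalues of the Sinc kernel operator is described by a formula of Bonami and Karoui in terms of elliptic integrals. We find the corresponding law in every dimension, for an arbitrary bounded Lipschitz domain $A$ in space and an arbitrary convex body $cB$ in frequency. The number of eigenvalues with $\lambda/(1-\lambda)>e^{2ct}$ is $c^d\N(t)+O(c^{d-1}\ln^3c)$, uniformly for $t$ bounded below. Here $\N(t)$ is a Monge--Amp\`ere mass of an extremal plurisubharmonic function attached to $A$, $B$ and $t$. This gives the exact exponential rate of each eigenvalue of index $O(c^d)$, on both sides of the plunge region, and the asymptotics of the Fredholm determinant. No commuting differential operator is needed. The remainder, which is of surface order up to logarithms, comes from a Koszul complex of weighted Bergman spaces.

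\section{Introduction}

Let $A\subset\R^d$ be a nonempty bounded open set with Lipschitz boundary, and let $B\subset\R^d$ be a compact convex set with nonempty interior. For a bandwidth $c>0$, let $PW_c$ be the space of functions in $L^2(\R^d)$ whose Fourier transform is supported in $cB$. The space and frequency limiting operator acts on $PW_c$ by
\begin{equation}
\mathcal Q_cf(x)=\frac1{(2\pi)^d}\int_A\int_{cB}e^{i(x-x')\cdot\xi}f(x')\,d\xi\,dx' .
\end{equation}
Its quadratic form is $\int_A|f|^2$, and its eigenvalues $1>\lambda_0(c)\geq\lambda_1(c)\geq\dots>0$ satisfy
\begin{equation}\label{trace}
\sum_n\lambda_n(c)=(2\pi)^{-d}|A||B|\,c^d .
\end{equation}
The eigenvalues are close to $1$ until the index approaches this trace, and then they plunge to $0$. The sizes of $1-\lambda_n$ before the plunge and of $\lambda_n$ after it govern the accuracy of approximation by the eigenfunctions and the stability of band-limited extrapolation.

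When $A$ and $B$ are the interval with endpoints $\pm1$, $\mathcal Q_c$ is the Sinc kernel operator and its eigenfunctions are the prolate spheroidal wave functions. Following work of Widom \cite{Widom}, Slepian \cite{Slepian2} and Landau and Widom \cite{LW}, Bonami and Karoui \cite{BK} proved that for $n\geq3$ and $1\le c\le\pi n/2$ the eigenvalue $\lambda_n(c)$ agrees, up to a power of $n$, with
\begin{equation}\label{BKformula}
\widetilde{\lambda_n(c)}=\frac12\exp\Big(-\frac{\pi^2(n+\frac12)}2\int_{\Phi\left(\frac{2c}{\pi(n+1/2)}\right)}^1\frac{ds}{s\,\E(s)^2}\Big).
\end{equation}
In this formula $\E$ is the complete elliptic integral of the second kind and $\Phi$ inverts $s\mapsto s/\E(s)$. Recent results before and near the plunge are due to Kulikov \cite{Kulikov} and Azimifard \cite{Az1}. The proof of \eqref{BKformula} relies on a differential operator that commutes with $\mathcal Q_c$. There is such an operator for two balls \cite{Slepian1}, but none is available for general domains.

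For general domains, the number of eigenvalues above a fixed threshold is known to first order by Landau \cite{Landau}, and to second order by Sobolev's proof of Widom's conjecture \cite{Sobolev}. For thresholds that are exponentially close to $0$ or $1$, the known results are bounds on the order of magnitude. We refer to Marceca, Romero and Speckbacher \cite{MRS}, to Kulikov and Dam Larsen \cite{KL}, and to Azimifard \cite{Az2}, who removed an extra logarithm from the bound of \cite{KL}. These bounds do not say what replaces \eqref{BKformula}, or even whether $c^{-1}\ln\lambda_n(c)$ has a limit when $n/c^d$ does. We answer both questions here.

\medskip

Write $z=x+iy\in\C^d$ and put
$$h(y)=\max_{\xi\in B}(-y\cdot\xi),\qquad A_1=\overline A,\qquad A_0=\R^d\setminus A.$$
Let $\mathcal L$ be the class of plurisubharmonic (psh) functions $u$ on $\C^d$ such that $u(z)-h(y)$ is bounded above. For $t\in\R$, define the extremal function
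\begin{equation}\label{defV}
V_t(z)=\sup\{u(z):\ u\in\mathcal L,\ u\le t\text{ on }A_1,\ u\le0\text{ on }A_0\}.
\end{equation}
We normalize the complex Monge--Amp\`ere measure so that, for smooth $u$,
$$\MA(u)=(2/\pi)^d\det\big(\partial^2u/\partial z_i\partial\bar z_j\big)\,dx\,dy .$$
We shall see that $V_t$ is continuous and psh, and that $\MA(V_t)$ is carried by the two contact sets
$$S_1=\{x\in A_1:V_t(x)=t\},\qquad S_0=\{x\in A_0:V_t(x)=0\}.$$
The profile that replaces the elliptic integrals is
\begin{equation}\label{defN}
\N(t)=\MA(V_t)(S_1)=\frac1t\int V_t\,\MA(V_t)\quad(t\neq0),\qquad \N(0)=\frac{|A||B|}{(2\pi)^d}.
\end{equation}
Our main result compares it with the counting function
$$N(c,t)=\#\Big\{n:\ \frac{\lambda_n(c)}{1-\lambda_n(c)}>e^{2ct}\Big\}.$$

\begin{theorem}\label{main}
For every $T>0$ there is a constant $C=C(A,B,T)$ such that, for all $c\geq2$ and all $t\geq-T$,
\begin{equation}\label{maineq}
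\big|N(c,t)-c^d\N(t)\big|\le C\,c^{d-1}(\ln c)^2\,\ln\big(2+\min(c,1/|t|)\big).
\end{equation}
\end{theorem}

The parameter $t$ may depend on $c$. One formula therefore covers the eigenvalues exponentially close to $1$, the exponentially small ones, and all the thresholds in between.

To pass to individual eigenvalues, let $V_\infty$ be defined by \eqref{defV} without the constraint on $A_1$, and let $t_*=\max_{A_1}V_\infty$.

\begin{theorem}\label{individual}
The function $\N$ vanishes on $[t_*,\infty)$ and is a decreasing homeomorphism from $(-\infty,t_*]$ onto $[0,\infty)$. Let $\Theta$ be its inverse and let $\kappa>1$. Then, as $c\to\infty$,
\begin{equation}\label{indeq}
\ln\frac{\lambda_n(c)}{1-\lambda_n(c)}=2c\,\Theta\Big(\frac n{c^d}\Big)+o(c)\qquad\text{uniformly for }0\le n\le\kappa c^d .
\end{equation}
The error is $O(c^{1/2}\ln^{3/2}c)$ when moreover $n\geq c^d/\kappa$, and it is $O(\ln c)$ when $n=0$.
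\end{theorem}

For two intervals, \eqref{BKformula} is exactly $\frac12\exp\big(2c\,\Theta((n+\frac12)/c)\big)$, as we check in Section 6. In that case the error term of \cite{BK} is smaller than ours.

The determinant $\det(I-\mathcal Q_c)$ is the probability that the free Fermi gas with Fermi sea $B$ has no particle in $cA$. For two balls it was studied in \cite{GLS}. We obtain its asymptotics for general shapes.

\begin{corollary}\label{hole}
One has $\displaystyle\ln\det(I-\mathcal Q_c)=-2c^{d+1}\int_0^{t_*}\N(t)\,dt+O(c^d\ln^3c)$.
\end{corollary}

Monge--Amp\`ere masses are known to govern exponential asymptotics in related problems. Examples are the solution by Zakharyuta and Nivoche of Kolmogorov's problem on widths \cite{Nivoche}, and the work of Berman and Boucksom \cite{BB}. The closest result is that of Finski \cite{Finski}, who found the limit distribution of the logarithms of the small eigenvalues of Toeplitz operators on compact complex manifolds. The leading term in \eqref{maineq} is a Paley--Wiener counterpart of these limit theorems. Most of our work concerns the remainder, for which we know of no counterpart. The difficulty is that $V_t$ is only H\"older continuous and its Monge--Amp\`ere measure is singular, so that Bergman kernel expansions do not apply to it. Instead we show that a local version of the counting function is nearly a polynomial in $c$. The model is the classical proof that Euler characteristics of powers of a line bundle are polynomials.

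\smallskip

The plan of the paper is the following. Section 2 recalls some classical tools and gives estimates of $V_t$ and of band-limited functions. In Section 3 we define the local counting function and show that it is stable. Theorem \ref{main} is proved in Section 4. Theorem \ref{individual} and Corollary \ref{hole} are proved in Section 5, and Section 6 contains examples.

A translation of $B$ changes neither the eigenvalues nor $\N$, so we assume that $0$ is interior to $B$. We fix a large $T$. The letter $C$ denotes constants that depend only on $A,B,T$, and any further dependence is shown by a subscript. We put
$$\|f\|_{[\tau]}=\max\big(e^{-\tau}\|f\|_{L^2(A_1)},\ \|f\|_{L^2(A_0)}\big).$$
By the min-max principle, $N(c,t)$ is the largest dimension of a subspace of $PW_c$ whose nonzero elements satisfy $\|f\|_{L^2(A_1)}>e^{ct}\|f\|_{L^2(A_0)}$.

\section{Estimates of the extremal function and of band-limited functions}

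We shall use the following classical results.

\begin{itemize}
\item[(BT)] (Bedford and Taylor \cite{BT}.) For continuous psh $u$, $\MA(u)$ is a positive measure, which is weakly continuous under locally uniform convergence of $u$. It vanishes on an open set if and only if $u$ is maximal there. This means that a psh function which is at most $u$ on the boundary of a relatively compact open subset is at most $u$ inside. Moreover, $u$ can be increased inside any given ball so as to become maximal in the ball, while remaining psh.

\item[(H1)] (H\"ormander \cite{Hor1}.) Let $\varphi$ be psh on a ball $\Omega$ and let $\alpha$ be a $\db$-closed $(0,q)$-form, $q\geq1$. Then $\alpha=\db v$ with $\int_\Omega|v|^2e^{-\varphi}\le C_\Omega\int_\Omega|\alpha|^2e^{-\varphi}$.

\item[(H2)] (\cite{Hor1}, \cite[Ch.~VIII]{Demailly}.) Let $\varphi$ be psh and $\psi$ be smooth and strictly psh on $\C^d$. Let $\alpha$ be a $\db$-closed $(0,1)$-form with compact support in a ball $\Omega$. Then $\alpha=\db v$ with $\int_{\C^d}|v|^2e^{-\varphi-\psi}\le C_{\Omega,\psi}\int|\alpha|^2e^{-\varphi}$.

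\item[(OT)] (Ohsawa and Takegoshi \cite{OT}.) If $\varphi$ is continuous and psh on a ball $\Omega$ and $z\in\Omega$, there is a holomorphic $f$ with $|f(z)|^2=e^{\varphi(z)}$ and $\int_\Omega|f|^2e^{-\varphi}\le C_\Omega$.

\item[(TE)] (Tian \cite{Tian}; Engli\v s \cite{Englis} for domains.) Let $\Psi$ be smooth and strictly psh near a closed ball $\overline\Omega$, and let $K_k$ be the Bergman kernel of $\Omega$ for the weight $e^{-2k\Psi}$. Then $k^{-d}K_k(z,z)e^{-2k\Psi(z)}dx\,dy\to\MA(\Psi)$ against continuous functions with compact support in $\Omega$.

\item[(W)] (Whitney \cite{Whitney}.) If a bounded function on a compact interval has all its finite differences of order $d+1$ bounded by $E$, then it is within $C_dE$ of a polynomial of degree at most $d$.
\end{itemize}

In (H2) we always take $\psi=2h_1(y)$, where $h_1$ is the convolution of $h$ with a Gaussian. This function has a positive definite Hessian, and $|h_1-h|\le C$.

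The Lipschitz condition enters through two of its consequences. First, for $r\le C$, the $r$-neighbourhood of $\partial A$ is covered by $O(r^{1-d})$ balls of radius $r$. Second, there are finitely many nondegenerate parallelepipeds $\Gamma$ with a vertex at $0$ such that, for $j=0,1$ and $x\in A_j$, one of them satisfies $x+\Gamma\subset A_j$.

\begin{lemma}\label{envelope}
For $|t|,|t'|\le T$ we have $|V_t-h|\le|t|$, $|V_t-V_{t'}|\le|t-t'|$ and
\begin{equation}\label{holder}
|V_t(z+w)-V_t(z)|\le C\big(\sqrt{|t||w|}+|w|\big),\qquad z,w\in\C^d .
\end{equation}
The function $V_t$ is psh and $\MA(V_t)$ is carried by $S_0\cup S_1$. Finally, $V_\infty$ is bounded on $\R^d$, so that $V_t=V_\infty$ for large $t$.
\end{lemma}

\begin{proof}
Call $u$ admissible if it competes in \eqref{defV}. The Phragm\'en--Lindel\"of principle on the half-planes $\{x+\zeta y:\operatorname{Im}\zeta>0\}$ shows that admissible functions satisfy $u\le h+\max(t,0)$. Also, $h+\min(t,0)$ is admissible. This gives the first inequality, and the second is obtained by subtracting constants.

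Let $u$ be admissible, $t\ne0$ and $x\in A_j$, and put $b=jt$. Choose complex affine coordinates $\zeta$, with origin at $x$, in which $x+(|t|/T)\Gamma$ becomes $[0,1]^d$. Then $u-b\le0$ on $[0,1]^d$, and $u-b\le C|t|$ when all $|\zeta_i|\le2$. Let $\omega$ be the harmonic measure of the circle in the disc of radius $2$ slit along $[0,1]$. The two-constants theorem, applied in each variable in turn, gives
$$u-b\le C|t|\sum_i\omega(\zeta_i)\le C|t|\,|\zeta|^{1/2}.$$
Outside this polydisc we have $|w|\geq|t|/C$, so that $u(x+w)-b\le|t|+C|w|\le C|w|$. Hence $u(\cdot+w)-C(\sqrt{|t||w|}+|w|)$ is admissible for every $w$. This proves \eqref{holder}. In particular $V_t$ is continuous, hence psh.

Take a small ball centred at a point outside $S_0\cup S_1$, and increase $V_t$ inside it as in (BT). By continuity and the maximum principle, the new function is still admissible. So it equals $V_t$, and $\MA(V_t)=0$ in the ball.

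Finally, let $A\subset\{|x_1|<r\}$, and let $u\in\mathcal L$ satisfy $u\le0$ on $A_0$. For real $x_2,\dots,x_d$, the Phragm\'en--Lindel\"of principle in $z_1$ gives $u\le C_B\operatorname{Re}\sqrt{r^2-z_1^2}$. Thus $V_\infty\le C_Br$ on $\R^d$.
\end{proof}

We assume from now on that $T>t_*+1$, so that $V_T=V_\infty$. By \eqref{holder}, if $0\le k\le4c$ then $kV_t$ has bounded oscillation on balls of radius $c^{-2}$. Therefore, for $c\geq2$ and $f$ holomorphic,
\begin{equation}\label{mean}
\big(|f(z)|+|\nabla f(z)|\big)^2e^{-2kV_t(z)}\le c^C\int_{|w-z|<c^{-2}}|f|^2e^{-2kV_t}.
\end{equation}
The next lemma is an inequality of Bernstein--Walsh type.

\begin{lemma}\label{BW}
For $c\geq2$, $|t|\le T$ and $f\in PW_c$, we have $|f|\le c^C\|f\|_{[ct]}\,e^{cV_t}$ on $\C^d$.
\end{lemma}

\begin{proof}
Let $f\neq0$ and $m=\max_{j=0,1}e^{-cjt}\sup_{A_j}|f|$. The function $c^{-1}\ln(|f|/m)$ is admissible, so $|f|\le me^{cV_t}$. Choose $j$ and $x\in A_j$ with $|f(x)|=me^{cjt}$. By \eqref{holder}, $|f|\le C|f(x)|$ on the complex ball of radius $c^{-2}$ about $x$. By Cauchy's estimates, $|f|\geq|f(x)|/2$ on the ball of radius $c^{-2}/C$. This ball meets $x+\Gamma\subset A_j$ in a set of measure at least $c^{-C}$. Hence $m\le c^C\|f\|_{[ct]}$.
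\end{proof}

For $t=T$ the lemma gives $\|f\|_{L^2(A_1)}\le c^Ce^{ct_*}\|f\|_{[cT]}$. When $c$ is large, this forces $\|f\|_{[cT]}=\|f\|_{L^2(A_0)}$, and so
\begin{equation}\label{topupper}
\frac{\lambda_0(c)}{1-\lambda_0(c)}\le c^Ce^{2ct_*}.
\end{equation}
Moreover $S_1$ is empty for $t>t_*$. It is thus enough to prove Theorem \ref{main} for $|t|\le T$.

\section{A local counting function}

In this section and the next, $0<|t|\le T$, and we write
$$V=V_t,\qquad \ell=\ln(2+1/|t|).$$
The constants do not depend on $t$.

We first separate the two contact sets. Since $V\le\min(t,0)$ on $\partial A$, \eqref{holder} provides a constant $a>0$ such that $V\le\min(t,0)+|t|/2$ at all real points within distance $4a|t|$ of $\partial A$. Let $\varrho(x)$ be the signed distance from $x$ to $\partial A$, counted positively in $A$, minus $2at$. Put
$$A^-=\{\varrho\geq2a|t|\}\subset A_1,\qquad A^+=\{\varrho>-2a|t|\}\supset A.$$
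Then $|A^\pm|=|A|+O(|t|)$. Considering the two signs of $t$ separately, we see that
\begin{equation}\label{gap}
V\le t-|t|/2\ \text{ on }A_1\setminus A^-,\qquad V\le-|t|/2\ \text{ on }A_0\cap A^+ .
\end{equation}
In particular $S_1\subset A^-$ and $S_0\cap A^+=\emptyset$. With $\theta(s)=\min(1,\max(0,s))$, define
$$\chi(x+iy)=\theta\Big(\frac12+\frac{\varrho(x)}{2(a|t|+|y|)}\Big)\,\theta(2-|y|),\qquad Z=\overline{\{0<\chi<1\}}.$$
The function $\chi$ has compact support, it is locally constant off $Z$, and $|\nabla\chi|\le C/|t|$. It equals $1$ within distance $|t|/C$ of $A^-$, and $0$ within distance $|t|/C$ of $\R^d\setminus A^+$. Hence
\begin{equation}\label{Nchi}
\N(t)=\int\chi\,\MA(V).
\end{equation}

Fix a ball $\Omega\subset\C^d$, centred at $0$ and independent of $t$, that contains the $2$-neighbourhoods of $A$ and of the support of $\chi$. For real $k\geq0$, let $H_k$ be the space of holomorphic functions on $\Omega$ for which
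$$\|f\|_k^2=\int_\Omega|f|^2e^{-2kV}$$
is finite. Let $\mathcal T_k$ be the compression to $H_k$ of the multiplication by $\chi$. It is compact and $0\le\mathcal T_k\le I$. We denote by $\Pi_k$ its spectral projection for the interval $(\frac12,1]$. The local counting function is
$$\nu(k)=\operatorname{rank}\Pi_k .$$
It is locally bounded in $k$, since the norms $\|\cdot\|_k$ are locally uniformly equivalent.

We want to show that the threshold $\frac12$ plays no role. The reason is that few holomorphic functions can live where the weight is maximal. Let $\Delta_r$ be the closed polydisc of radius $r$ centred at $0$.

\begin{lemma}\label{division}
Let $1\le\sigma\le\Lambda$. Let $\varphi$ be continuous, psh and maximal near $\Delta_8$. Assume that $|\varphi|\le\Lambda$ on $\Delta_8$, and that $|\varphi(z)-\varphi(z')|\le1$ there whenever $\max_i|z_i-z_i'|\le e^{-\sigma}$. Then there are at most $C_d\,\sigma\Lambda^{d-1}$ linear conditions, each on finitely many Taylor coefficients at $0$, such that every $f$ holomorphic near $\Delta_8$ which satisfies them also satisfies
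$$\sup_{\Delta_1}|f|e^{-\varphi}\le e^{-\sigma}\sup_{\Delta_8}|f|e^{-\varphi}.$$
\end{lemma}

\begin{proof}
Let $m=\lceil C_1\sigma\rceil$ and $D=\lceil C_1\Lambda\rceil$, with $C_1=C_1(d)$ large. Let $P$ be the sum of those terms of the Taylor series of $f$ that have degree less than $D$ in each variable. We require that
$$P=gF,\qquad g(z)=\prod_{i=1}^d(z_i^m-1),$$
for some polynomial $F$. This makes $D^d-(D-m)^d\le dmD^{d-1}$ conditions.

Assume that $|f|\le e^\varphi$ on $\Delta_8$. On $\Delta_4$, Cauchy's estimates give
$$|f-P|\le d\,2^{d-D}e^\Lambda\le\tfrac12e^{\varphi-\sigma},$$
and in particular $|P|\le2e^\varphi$.

Let $\delta=\min(e^{-\sigma},1/m)$, and let $z$ be on the topological boundary of $\Delta_2$. If $z_i$ is within $\delta/2$ of an $m$-th root of unity, let $\gamma_i$ be the circle of radius $\delta$ about $z_i$. Otherwise let $\gamma_i=\{z_i\}$. In both cases $\gamma_i$ stays at distance at least $\delta/2$ from all the roots, so $|\zeta^m-1|\geq\delta/C$ on $\gamma_i$. For at least one $i$ we have $|z_i|=2$, and then $|z_i^m-1|\geq2^{m-1}$. The maximum principle on $\prod\gamma_i$ yields
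$$|F(z)|\le C\,2^{-m}\delta^{-d}e^{\varphi(z)}.$$
Since $\ln|F|$ is psh and $\varphi$ is maximal, this inequality holds in the whole of $\Delta_2$. On $\Delta_1$ we have $|g|\le2^d$. So $|P|\le\frac12e^{\varphi-\sigma}$ on $\Delta_1$ if $C_1$ is large enough, and the lemma follows.
\end{proof}

\begin{proposition}\label{projection}
Let $M\geq1$, $k\geq3$ and $\ln k\le\sigma\le Mk|t|$. There is a closed subspace of $H_k$, of codimension at most $R=C_M\,\ell\sigma k^{d-1}$, on which
\begin{equation}\label{proj}
\|1_Zf\|_k+\|\Pi_kf-\chi f\|_k\le e^{-\sigma}\|f\|_k .
\end{equation}
Consequently:
\begin{itemize}
\item[(i)] If $\|\chi f\|_k>e^{-\sigma}\|f\|_k$ for all nonzero $f$ in a subspace $W\subset H_k$, then $\dim W\le\nu(k)+R$.
\item[(ii)] There is a subspace of $H_k$, of dimension at least $\nu(k)-R$, on which $\|1_Zf\|_k+\|(1-\chi)f\|_k\le e^{-\sigma}\|f\|_k$.
\end{itemize}
\end{proposition}

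\begin{proof}
A point of $Z$ with $|y|<1$ satisfies $|\varrho(x)|\le a|t|+|y|$. So it lies within $C(|t|+|y|)$ of $\partial A$, and its distance to $S_0\cup S_1$ is at least
$$\max(|y|,\,a|t|-|y|)\geq(a|t|+|y|)/3.$$
The rest of $Z$ is bounded and lies in $\{|y|\geq1\}$. We can therefore cover $Z$ by polydiscs of dyadic radii $r\in[|t|/C,1]$, with $O(r^{1-d})$ polydiscs of each radius, whose $9$-fold enlargements miss $S_0\cup S_1$ and stay within distance $1$ of $Z$. The number of radii is $O(\ell)$.

On each enlarged polydisc, $kV$ is maximal and has oscillation $O(kr)$, by Lemma \ref{envelope}. We rescale, subtract a constant, and apply Lemma \ref{division} with $C_M\sigma$ in place of $\sigma$ and with $\Lambda=C_M'kr$. Its continuity assumption follows from \eqref{holder}. The total number of conditions is at most
$$C_M\sum_rr^{1-d}\sigma(kr)^{d-1}\le C_M\,\ell\sigma k^{d-1}.$$
Let $H'$ be the subspace that they define, and let $\varepsilon=e^{-\sigma}/4$. The function $\chi f-\mathcal T_kf$ is the solution of least norm of $\db v=f\db\chi$. By (H1),
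$$\|\chi f-\mathcal T_kf\|_k\le C|t|^{-1}\|1_Zf\|_k\le CMk\|1_Zf\|_k.$$
Using \eqref{mean}, and taking the multiple of $\sigma$ above large enough, we find that both $\|1_Zf\|_k$ and $\|\chi f-\mathcal T_kf\|_k$ are at most $\varepsilon^2\|f\|_k$ on $H'$. Hence, on $H'$,
$$\langle(\mathcal T_k-\mathcal T_k^2)f,f\rangle=\int\chi(1-\chi)|f|^2e^{-2kV}+\|\chi f-\mathcal T_kf\|_k^2\le2\varepsilon^4\|f\|_k^2 .$$
So $\mathcal T_k$ has at most $\operatorname{codim}H'$ eigenvalues in $[\varepsilon,1-\varepsilon]$. If $f\in H'$ is orthogonal to the corresponding eigenvectors, then $\|\Pi_kf-\mathcal T_kf\|_k\le\varepsilon\|f\|_k$, and \eqref{proj} follows.

To get (i) and (ii), intersect the subspace on which \eqref{proj} holds with the kernel and with the range of $\Pi_k$, respectively.
\end{proof}

\section{Sharp estimate of the counting function}

\noindent{\bf Sketch of the proof of Theorem \ref{main}.}
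\smallskip

The first step shows that $N(c,t)$ is close to $\nu(c)$. It also evaluates $\nu(k)$ when $k|t|$ is of order $\ln k$. The second step is the central one: the finite differences of $\nu$ of order $d+1$ are Euler characteristics of an almost exact complex, and hence they are small. So $\nu$ is close to a polynomial of degree $d$ on each dyadic interval. The third step identifies the limit of $\nu(k)/k^d$, with no rate. In the fourth step we compare the polynomials of consecutive intervals, and this produces the rate.

Throughout the section, $c$ and $k$ are larger than a constant $c_*=c_*(A,B,T)$, and we write
$$\mathcal E(k)=\ell\,k^{d-1}\ln k .$$
When $k|t|\geq\ln k$, Proposition \ref{projection} applies with $\sigma=M\ln k$ and $R=C_M\mathcal E(k)$. In that case $\chi=1$ within distance $k^{-2}$ of $A^-$, and $\chi=0$ within distance $k^{-2}$ of $\R^d\setminus A^+$.

\medskip
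\noindent{\bf First step: comparison of $N$ and $\nu$.}

\begin{lemma}\label{extension}
Let $k|t|\geq\ln k$, $c=k+1$, and let $M$ be large enough. There is a subspace of $PW_c$, of dimension at least $\nu(k)-C_M\mathcal E(k)$, on which
$$\|F\|_{L^2(\R^d\setminus A^+)}\le k^{C-M}\|F\|_{[ct]},\qquad\|F\|_{L^2(A_0\cap A^+)}\le k^Ce^{-k|t|/2}\|F\|_{[ct]}.$$
The exponent $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
Let $f$ belong to the subspace of Proposition \ref{projection}(ii), with $\|f\|_k=1$. Let $v$ be the solution of $\db v=f\db\chi$ on $\C^d$ that has least norm for the weight $e^{-2kV-2h_1}$. By (H2),
$$\int_{\C^d}|v|^2e^{-2kV-2h_1}\le k^{C-2M}.$$
The function $F=\chi f-v$ is entire and depends linearly on $f$. Since $\int|F|^2e^{-2ch}$ is finite, the mean value inequality shows that $F\in L^2(\R^d)$ and that $Fe^{-ch}$ is bounded. By the Paley--Wiener theorem, $F\in PW_c$. We have $\|F\|_k\geq\frac12$. So $f\mapsto F$ is injective, and Lemma \ref{BW} gives $\|F\|_{[ct]}\geq k^{-C}$.

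It remains to integrate \eqref{mean}, applied to $F$, over the two real sets. On $\R^d\setminus A^+$ we have $V\le0$, and $F=-v$ on the balls that appear. On $A_0\cap A^+$ we have $V\le-|t|/2$ by \eqref{gap}.
\end{proof}

\begin{proposition}\label{transfer}
There is a constant $K_0\geq2$ such that, if $c|t|\geq K_0\ln c$, then
\begin{equation}\label{Nnu}
\nu(c-1)-C\mathcal E(c)\le N(c,t)\le\nu(c)+C\mathcal E(c).
\end{equation}
Moreover, for every $K\geq1$, if $\ln k\le k|t|\le K\ln k$, then
\begin{equation}\label{initial}
|\nu(k)-\N(0)k^d|\le C_K\mathcal E(k).
\end{equation}
\end{proposition}

\begin{proof}
For $M$ and $K_0$ large, the nonzero functions of Lemma \ref{extension} satisfy $\|F\|_{L^2(A_0)}<\|F\|_{[ct]}$, that is, $\|F\|_{L^2(A_1)}>e^{ct}\|F\|_{L^2(A_0)}$. This is the left half of \eqref{Nnu}.

Conversely, let $f\in PW_c$ satisfy $\|f\|_{L^2(A_1)}=e^{ct}$ and $\|f\|_{L^2(A_0)}<1$. By Lemma \ref{BW}, $|f|\le c^Ce^{cV}$, and so $\|f\|_c\le c^C$. There is a point $x\in A$ with $|f(x)|\geq e^{ct}/C$. At this point $t-C(\ln c)/c\le V(x)\le t$. For $K_0$ large, \eqref{gap} forces $x\in A^-$. Then \eqref{mean} gives $\|\chi f\|_c\geq c^{-C}\|f\|_c$, and Proposition \ref{projection}(i) gives the right half of \eqref{Nnu}.

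We turn to \eqref{initial}. Now $e^{k|t|}\le k^K$. If $M$ is large in terms of $K$, the functions of Lemma \ref{extension} have a fraction at least $1-1/k$ of their energy in $A^+$. The trace formula \eqref{trace} for $A^+$ then gives
$$(1-1/k)\big(\nu(k)-C_K\mathcal E(k)\big)\le(2\pi)^{-d}|A^+||B|(k+1)^d\le\N(0)k^d+C_K\mathcal E(k).$$

For the lower bound, consider the limiting operator of $A^-$ on $PW_k$. If $f\in PW_k$ has norm $1$ and vanishes to order $j$ at $0$, then Bernstein's inequality and Taylor's formula give $|f|\le Ck^{d/2}(Ck)^j/j!$ on $A_1$. Hence the eigenvalues of index larger than $Ck^d$ have a bounded sum. It follows that at least $(2\pi)^{-d}|A^-||B|k^d-C$ eigenvalues exceed $k^{-d}$. A function $f$ of norm $1$ in the span of their eigenvectors satisfies $|f(x)|\geq k^{-C}$ at some $x\in A^-$. By Lemma \ref{BW} and \eqref{mean}, $\|\chi f\|_k\geq k^{-C-2K}\|f\|_k$. We conclude by Proposition \ref{projection}(i).
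\end{proof}

\medskip
\noindent{\bf Second step: finite differences of $\nu$.}
\smallskip

We first represent the weight by $d+1$ holomorphic functions.

\begin{lemma}\label{corona}
For $0\le m\le4c$ there is a holomorphic map $p=(p_0,\dots,p_d):\Omega\to\C^{d+1}$ such that
$$|p|\geq c^{-C}e^{mV},\qquad|p|+|\nabla p|\le c^Ce^{mV}\qquad\text{on }\Omega.$$
\end{lemma}

\begin{proof}
Let $(e_i)$ be an orthonormal basis of the Bergman space of $3\Omega$ for the weight $e^{-2mV}$. By (OT) and \eqref{mean},
$$1/C\le e^{-2mV}\sum_i|e_i|^2\le c^C\qquad\text{on }2\Omega.$$
Put $p_j=\sum_i\gamma_{ij}e_i$, where the $\gamma_{ij}$ are independent standard complex Gaussian variables. These series converge locally uniformly, almost surely. By Markov's inequality, $\int_{2\Omega}|p|^2e^{-2mV}\le c^C$ with probability at least $\frac12$. On this event, \eqref{mean} gives $|p|+|\nabla p|\le c^{C_1}e^{mV}$ on $\Omega$, for a constant $C_1$.

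Take a $\delta$-net of $\Omega$ with $O(\delta^{-2d})$ points, where $\delta\le c^{-2}$. The probability that $|p|\le c^{C_1+1}\delta e^{mV}$ at some point of the net is at most
$$C\delta^{-2d}(c^{C_1+1}\delta)^{2d+2}.$$
This is less than $\frac12$ when $\delta=c^{-C_2}$ with $C_2$ large. So for some choice of $p$ the upper bound holds on $\Omega$, and $|p|>c^{C_1+1}\delta e^{mV}$ on the net. The bound on $\nabla p$ and \eqref{holder} then give the lower bound on $\Omega$.
\end{proof}

\begin{proposition}\label{koszul}
Let $c|t|\geq\ln c$, $m\geq0$ and $c\le k\le k+(d+1)m\le4c$. Then
$$\Big|\sum_{s=0}^{d+1}(-1)^s\binom{d+1}s\nu\big(k+(d+1-s)m\big)\Big|\le C\mathcal E(c).$$
\end{proposition}

\begin{proof}
For $0\le s\le d+1$, put $\mathcal H^s=H_{k+(d+1-s)m}\otimes\bigwedge^s\C^{d+1}$, and let $\mathcal H$ be the orthogonal sum of these spaces. Let $\iota:\mathcal H^s\to\mathcal H^{s-1}$ be the contraction with the vector $p$ of Lemma \ref{corona}. Then $\iota^2=0$ and $\|\iota\|\le c^C$.

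We claim that this Koszul complex is exact, with polynomial bounds. We follow H\"ormander's argument in \cite{Hor2}. Consider more generally square integrable $(0,q)$-forms with values in $\bigwedge^s\C^{d+1}$, measured with the weight of $\mathcal H^s$. The operators $\iota$ and $\db$ act on different factors and commute. We prove, by descending induction on $s$ and for all $q$, that
\begin{equation}\label{exact}
\iota v=0,\ \db v=0\quad\Longrightarrow\quad v=\iota w\ \text{ with }\ \db w=0,\ \|w\|\le c^C\|v\|.
\end{equation}
This is trivial for $s>d+1$. Let $g=\bar p/|p|^2$, so that $|g|+|\db g|\le c^Ce^{-mV}$. Given $v$ of degree $s$, put $w_1=g\wedge v$. Then $\iota w_1=v$, and both $w_1$ and $\db w_1=\db g\wedge v$ have norm at most $c^C\|v\|$. The form $\db w_1$ has degree $s+1$ and is annihilated by $\iota$ and by $\db$. By induction, $\db w_1=\iota w_2$ with $\db w_2=0$. By (H1), $w_2=\db w_3$ with $\|w_3\|\le c^C\|v\|$. The form $w=w_1-\iota w_3$ satisfies \eqref{exact}.

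Now let $v\in\mathcal H$, and write $v=v_1+v_2$ with $v_1\in\ker\iota$ and $v_2\perp\ker\iota$. Applying \eqref{exact} to $v_1$ gives $\|v_1\|^2=\langle\iota^*v,w\rangle\le c^C\|\iota^*v\|\|v_1\|$. Applying it to $\iota v$ gives $\|v_2\|\le c^C\|\iota v\|$. The ranges of $\iota$ and $\iota^*$ are orthogonal, so the operator $\mathcal D=\iota+\iota^*$ satisfies
\begin{equation}\label{dirac}
\|\mathcal Dv\|\geq c^{-C_3}\|v\|
\end{equation}
for a constant $C_3$. It exchanges the even and odd degrees.

Let $\Pi$ be the orthogonal projection that acts on $\mathcal H^s$ as $\Pi_{k+(d+1-s)m}\otimes I$. The operator $\iota$ is also bounded by $c^C$ on the ambient $L^2$ spaces, where it commutes with $\chi$. Therefore
$$[\iota,\Pi]=\iota(\Pi-\chi)-(\Pi-\chi)\iota\qquad\text{on }\mathcal H.$$
We apply \eqref{proj} with $\sigma$ a large multiple of $\ln c$, and we use $[\iota^*,\Pi]=-[\iota,\Pi]^*$. This gives
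$$[\mathcal D,\Pi]=G_1+G_2,\qquad\operatorname{rank}G_1\le C\mathcal E(c),\qquad\|G_2\|<c^{-C_3}.$$
If $\Pi v=v$, $G_1v=0$ and $\Pi\mathcal Dv=0$, then $\mathcal Dv=G_2v$, and so $v=0$ by \eqref{dirac}. Thus $\Pi\mathcal D$ maps the even part of the range of $\Pi$ into the odd part, and the odd part into the even part, with kernels of dimension at most $C\mathcal E(c)$. The dimensions of the two parts therefore differ by at most $C\mathcal E(c)$. This is the required inequality.
\end{proof}

\medskip
\noindent{\bf Third step: the leading coefficient.}

\begin{lemma}\label{leading}
For fixed $t$, $\nu(k)/k^d\to\N(t)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Let $0<\eta<|t|/3$. By convolution and addition of a small multiple of $|z|^2$, we find a smooth strictly psh function $\Psi$ with $|\Psi-V|\le\eta$ near $\overline\Omega$. Let $\mathcal T_k^\Psi$ be defined like $\mathcal T_k$, with $\Psi$ in place of $V$. By (TE),
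$$k^{-d}\operatorname{tr}\mathcal T_k^\Psi\longrightarrow\int\chi\,\MA(\Psi).$$
The norms defined by $\Psi$ and by $V$ differ by a factor at most $e^{\eta k}$. Apply Proposition \ref{projection} with $M=1$ and $\sigma=3\eta k$, so that $R\le C\ell\eta k^d$. By (ii), at least $\nu(k)-R$ eigenvalues of $\mathcal T_k^\Psi$ are at least $1-e^{-\eta k}$. By (i), at most $\nu(k)+R$ of them exceed $e^{-\eta k}$.

The support of $\chi$ lies in $\beta\Omega$ for some $\beta<1$. If $f$ vanishes to order $j$ at $0$, then $\int_{\beta\Omega}|f|^2\le\beta^{2j}\int_\Omega|f|^2$. Hence the eigenvalue of $\mathcal T_k^\Psi$ of index $\binom{j+d-1}d$ is at most $e^{Ck}\beta^{2j}$. So the eigenvalues of index larger than $Ck^d$ have sum $o(1)$, and therefore the same is true of all the eigenvalues that are at most $e^{-\eta k}$. We get
$$\limsup_{k\to\infty}\Big|\frac{\nu(k)}{k^d}-\int\chi\,\MA(\Psi)\Big|\le C\ell\eta.$$
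Let $\eta\to0$, and use (BT) and \eqref{Nchi}.
\end{proof}

\medskip
\noindent{\bf Fourth step: proof of Theorem \ref{main}.}
\smallskip

Let $c_0$ be the smallest number $\geq c_*$ such that $c_0|t|\geq K_0\ln c_0$, and let $c_j=2^jc_0$. By Proposition \ref{koszul} and (W), there are polynomials $P_j(k)=\sum_{i=0}^db_{j,i}k^i$ such that
$$|\nu-P_j|\le C\mathcal E(c_j)\qquad\text{on }[c_j,4c_j].$$
On $[c_0,4c_0]$ we have $k|t|\le C\ln k$. So by \eqref{initial} we may take $P_0(k)=\N(0)k^d$.

The polynomial $P_{j+1}-P_j$ is $O(\mathcal E(c_j))$ on $[2c_j,4c_j]$. After rescaling this interval to $[2,4]$, we obtain
\begin{equation}\label{coeff}
|b_{j+1,i}-b_{j,i}|\le C\ell\,c_j^{d-1-i}\ln c_j .
\end{equation}
For $i=d$ the right-hand side is summable in $j$, and by Lemma \ref{leading} the limit of $b_{j,d}$ is $\N(t)$. For $i<d$ we sum \eqref{coeff} starting from $b_{0,i}=0$. This gives
$$|b_{j,d}-\N(t)|\le C\ell\,\frac{\ln c_j}{c_j},\qquad|b_{j,i}|\le C\ell\,c_j^{d-1-i}\ln^2c_j\quad(i<d).$$
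Consequently
\begin{equation}\label{nufinal}
|\nu(k)-\N(t)k^d|\le C\ell\,k^{d-1}\ln^2k,\qquad k\geq c_0 .
\end{equation}
Since $(\ln c_0)/c_0\le|t|$, the case $j=0$ also gives
\begin{equation}\label{nearzero}
|\N(t)-\N(0)|\le C|t|\ln(2+1/|t|).
\end{equation}

Let $c$ be large and put $t_c=2K_0(\ln c)/c$. If $|t|\geq t_c$, then $c-1\geq c_0$, and \eqref{maineq} follows from \eqref{Nnu} and \eqref{nufinal}. If $|t|<t_c$, the value $t=0$ being now allowed, then
$$N(c,t_c)\le N(c,t)\le N(c,-t_c).$$
By \eqref{nearzero}, $\N(t)$ and $\N(\pm t_c)$ differ by $O(c^{-1}\ln^2c)$, so \eqref{maineq} holds again. For bounded $c$, both $N(c,t)$ and $\N(t)$ are bounded, by \eqref{trace} and \eqref{nearzero}. Theorem \ref{main} is proved.\qed

\section{Decay estimates of individual eigenvalues}

By Theorem \ref{main}, $\N$ is nonincreasing. It is continuous at $0$ by \eqref{nearzero}. It is continuous at $t\neq0$ by (BT) and Lemma \ref{envelope}, because \eqref{Nchi} holds with the same $\chi$ for all parameters close to $t$. We know that $\N(0)>0$ and that $\N$ vanishes beyond $t_*$. Hence $t_*>0$ and $\N(t_*)=0$. Two more properties are needed.

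\begin{lemma}\label{ends}
We have $\ln\frac{\lambda_0(c)}{1-\lambda_0(c)}=2ct_*+O(\ln c)$. Moreover $\N(t)>0$ for $t<t_*$, and $\N(t)\to\infty$ as $t\to-\infty$.
\end{lemma}

\begin{proof}
Choose $x_0\in A_1$ with $V_\infty(x_0)=t_*$, and let $k=c-2$. Let $\omega$ be a cut-off function equal to $1$ on the ball of radius $c^{-2}/2$ about $x_0$, supported in the double ball, with $|\nabla\omega|\le Cc^2$. We solve $\db v=\db\omega$ by (H2), with $\varphi=2kV_\infty+2d\ln|z-x_0|$. Then $v(x_0)=0$, and by \eqref{mean} the entire function $\omega-v$ is bounded by
$$c^C(1+|z|)^de^{k(V_\infty-t_*)+h}.$$
Multiply it by a fixed Schwartz function in $PW_1$ that equals $1$ at $x_0$. We obtain $f\in PW_c$ with
$$f(x_0)=1,\qquad\sup_{\R^d}|f|\le c^C,\qquad\|f\|_{L^2(A_0)}\le c^Ce^{-ct_*}.$$
By Bernstein's inequality, $|f|\geq\frac12$ on a real ball of radius $c^{-C}$ about $x_0$. Together with \eqref{topupper}, this proves the first assertion.

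Let $G(x)=\prod_i\frac{\sin bx_i}{bx_i}$, where $b>0$ is so small that $[-b,b]^d\subset B$ and $G\geq\frac12$ on $\Omega\cap\R^d$. If $P$ is a polynomial of degree at most $j$ whose largest coefficient has modulus $1$, then $PG^jf\in PW_{c+j}$ and
$$\|PG^jf\|_{L^2(\R^d)}\geq c^{-Cj},\qquad\|PG^jf\|_{L^2(A_0)}\le C^jc^Ce^{-ct_*}.$$
Take $j=\lceil c^{1-1/(2d)}\rceil$. For $t<t_*$ and $c$ large, we get $N(c+j,t)\geq j^d/d!\geq c^{d-1/2}/d!$. This exceeds the remainder in Theorem \ref{main}, so $\N(t)>0$.

Finally, let $K\geq1$ and $j=\lfloor Kc\rfloor$, and fix a nonzero $f_1\in PW_1$. The functions $P(x)\,G(x/(2K))^jf_1(x)$ belong to $PW_c$. Their norm is at most $C_K^j$ in $L^2(\R^d)$ and at least $C^{-j}$ in $L^2(A)$. Hence $\N(-C_K')\geq K^d/d!$ for some constant $C_K'$.
\end{proof}

\begin{lemma}\label{strict}
For $|t|\le T-1$ and $\varepsilon>0$ small enough, $\N(t-C\sqrt\varepsilon)\geq(1+\varepsilon)^d\N(t)$.
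\end{lemma}

\begin{proof}
To $f\in PW_{(1+\varepsilon)c}$ we associate $g(x)=f(x/(1+\varepsilon))$, which belongs to $PW_c$. For $j=0,1$, the sets $(1+\varepsilon)^{\pm1}A_j\setminus A_j$ lie within $C\varepsilon$ of $\partial A$. On them $V_s\le js+C\sqrt\varepsilon$ for all $|s|\le T$, by \eqref{holder}. Lemma \ref{BW}, applied to $f$ and to $g$, gives
$$L^{-1}\|f\|_{[\tau]}\le\|g\|_{[\tau]}\le L\|f\|_{[\tau]},\qquad L=c^Ce^{Cc\sqrt\varepsilon},\quad|\tau|\le Tc.$$
Let $\tau=(1+\varepsilon)ct$ and $\tau'=\tau-3\ln L$. If $\|f\|_{L^2(A_1)}>e^\tau\|f\|_{L^2(A_0)}$, then $\|f\|_{[\tau']}=L^3\|f\|_{[\tau]}$. So
$$\|g\|_{[\tau']}\geq L\|g\|_{[\tau]}>\|g\|_{L^2(A_0)},$$
which means that $\|g\|_{L^2(A_1)}>e^{\tau'}\|g\|_{L^2(A_0)}$. Thus $N(c,\tau'/c)\geq N((1+\varepsilon)c,t)$. Divide by $c^d$ and let $c\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{individual}]
Since $T$ is arbitrary, the two lemmas show that $\N$ is a decreasing homeomorphism from $(-\infty,t_*]$ onto $[0,\infty)$. By Lemma \ref{strict}, $\Theta$ is H\"older continuous with exponent $\frac12$ on compact subsets of $(0,\infty)$.

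Put $t_n=\frac1{2c}\ln\frac{\lambda_n}{1-\lambda_n}$. We have $t_n>t$ if and only if $N(c,t)>n$. Choose $T$ with $\N(-T)>\kappa+1$. Theorem \ref{main} gives, with $\varepsilon_c=Cc^{-1}\ln^3c$,
\begin{equation}\label{sandwich}
\Theta\big(n/c^d+\varepsilon_c\big)\le t_n\le\Theta\big(n/c^d-\varepsilon_c\big).
\end{equation}
The upper bound requires $n/c^d\geq\varepsilon_c$. For smaller $n$ we use instead $t_n\le t_*+C(\ln c)/c$, from \eqref{topupper}. The uniform continuity of $\Theta$ on $[0,\kappa+1]$ now gives \eqref{indeq}. The H\"older continuity gives the error for $n\geq c^d/\kappa$, and Lemma \ref{ends} gives the error for $n=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{hole}]
We have
$$-\ln(1-\lambda_n)=\ln(1+e^{2ct_n})=2c\max(t_n,0)+O(\lambda_n).$$
For large $c$, $\sum_n\max(t_n,0)=\int_0^TN(c,t)\,dt$. It remains to use Theorem \ref{main} and \eqref{trace}.
\end{proof}

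\section{Examples}

\noindent{\bf Example 1:} Let $A=(-1,1)$ and $B=[-1,1]$. Then $h(y)=|y|$ and $\MA(u)=\Delta u/(2\pi)$. Let $\K,\E$ be the complete elliptic integrals of modulus $s\in(0,1)$, and let $\K',\E'$ be those of modulus $\sqrt{1-s^2}$. In the upper half-plane, consider
$$u(z)=t+\frac1s\operatorname{Im}\int_0^z\sqrt{\frac{1-s^2\zeta^2}{1-\zeta^2}}\,d\zeta,\qquad t=-\frac{\K'-\E'}s,$$
and extend it by $u(\bar z)=u(z)$. This function equals $t$ on $[-1,1]$, increases from $t$ to $0$ on $[1,1/s]$, and vanishes for real $|x|\geq1/s$. It is even and subharmonic, it is harmonic off $[-1,1]$ and these two half-lines, and $u-|y|$ is bounded. By the maximum principle, $u=V_t$. Hence
$$\N(t)=\frac1{\pi s}\int_{-1}^1\sqrt{\frac{1-s^2x^2}{1-x^2}}\,dx=\frac{2\E}{\pi s}.$$
The equation $c\N(t)=n+\frac12$ thus reads $s=\Phi\big(\frac{2c}{\pi(n+1/2)}\big)$. Legendre's relation $\E\K'+\E'\K-\K\K'=\pi/2$ gives
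$$\frac d{ds}\,\frac{\K'-\E'}{\E}=-\frac\pi{2s\E^2},\qquad\text{so that}\qquad\int_s^1\frac{dr}{r\,\E(r)^2}=\frac2\pi\,\frac{\K'-\E'}{\E}.$$
The exponent in \eqref{BKformula} is therefore equal to $2ct$, as announced in the introduction.

Before the plunge, the same argument with $u(z)=t+\operatorname{Im}\int_0^z\sqrt{(s^2-\zeta^2)/(1-\zeta^2)}\,d\zeta$ gives
$$t=\E'-s^2\K',\qquad\N(t)=\frac2\pi\big(\E-(1-s^2)\K\big),\qquad t_*=1.$$

\medskip
\noindent{\bf Example 2:} The Fourier transform, a dilation and complex conjugation show that the eigenvalues do not change when $A$ and $B$ are exchanged. Our results therefore apply as soon as one of the two sets is convex and the other is Lipschitz. For instance, they cover a convex window with an annular or multiband spectrum. When both sets are convex, Theorem \ref{main} yields the identity
$$\N_{A,B}(t)=\N_{B,A}(t),\qquad t\in\R,$$
between the masses of two different Monge--Amp\`ere obstacle problems.

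\begin{remark}
The convexity of one of the sets is essential to our method, since the growth of an entire function detects only the convex hull of its spectrum. We do not know whether $c^{-d}N(c,t)$ has a limit for $t\neq0$ when neither set is convex. We also do not claim that the powers of the logarithm in \eqref{maineq} are optimal.
\end{remark}

\end{document}
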